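\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{observation}[theorem]{Observation}
\numberwithin{equation}{section}

\title[Curved multilinear operators below the exponent $1/2$]{The multilinear Hilbert transform and maximal function along the moment curve at and below the exponent $r=1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Curved multilinear Hilbert transform, maximal function, quasi-Banach range, smoothing inequality, nonlinear projections.}

\begin{document}

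\begin{abstract}
Let $n\ge3$ and $\Gamma(t)=(t,t^2,\dots,t^n)$. We prove that the $n$-linear Hilbert transform and maximal function along $\Gamma$ map $L^{p_1}(\R)\times\dots\times L^{p_n}(\R)$ into $L^r(\R)$ whenever $1<p_i<\infty$ and
$$\frac1r=\sum_i\frac1{p_i}<2+c_*\min_i\Big(1-\frac1{p_i}\Big),$$
where $c_*=c_*(n)>0$. This includes all the exponents with $r=\frac12$ and gives the first bounds with $r<\frac12$, whose existence was left open by Guo, Li and Zhan. For $n=3$ the condition is sharp up to the value of $c_*$, which cannot exceed $2$.
\end{abstract}

\maketitle

\section{Introduction}

Fix $n\ge3$ and let $\Gamma(t)=(t,t^2,\dots,t^n)$. The subject of this paper is the pair of operators
\begin{align*}
H_\Gamma(f_1,\dots,f_n)(x)&:=\mathrm{p.v.}\int_\R\prod_{i=1}^nf_i(x+t^i)\,\frac{dt}t,\\
M_\Gamma(f_1,\dots,f_n)(x)&:=\sup_{\e>0}\frac1{2\e}\int_{-\e}^{\e}\prod_{i=1}^n|f_i(x+t^i)|\,dt .
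\end{align*}
We want to know how small $r$ can be in a bound $L^{p_1}\times\dots\times L^{p_n}\to L^r$ with
\begin{equation}\label{holder}
1<p_i<\infty,\qquad \frac1r=\sum_{i=1}^n\frac1{p_i}.
\end{equation}
These conditions allow any $r>\frac1n$, but the existing theory stops at $\frac12$ for every $n$.

\subsection{Historical background and motivation}

The work closest to ours falls into three groups.

\begin{itemize}
\item \emph{The bilinear case.} The bilinear Hilbert transform along curves was first bounded by Li \cite{Li} for monomials, and then by Lie \cite{Lie} for general non-flat curves. Li and Xiao \cite{LX} treated both operators along polynomials. For the parabola they obtained all $p_1,p_2>1$. Gaitan and Lie \cite{GL} bounded the maximal function along non-flat curves by running its analysis in parallel with that of the singular integral.

\item \emph{The case $n\ge3$, $r>\frac12$.} Hu and Lie \cite{HL1} bounded the trilinear operator $H_\Gamma$ in the Banach range. In \cite{HL2} they reached $r>\frac12$, for $H_\Gamma$ when $n=3$ and for $M_\Gamma$ for all $n$; see also \cite{BK} for $M_\Gamma$ with $r\ge1$. Guo, Li and Zhan \cite{GLZ} treated $H_\Gamma$ for general $n$.

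\item \emph{The case $r<\frac12$.} Here only negative results were available. For $n=3$ it is shown in \cite[Appendix B]{GLZ} that for each $r\in(\frac13,\frac12)$ some exponents fail, and that the symmetric exponents fail when $r<\frac5{12}$. Whether other exponents with $r\in(\frac13,\frac12)$ give a bounded operator is left open in \cite[Remark B.2]{GLZ}. For the flat single-scale analogue, Christ \cite{Ch} showed that one can go below $\frac12$ for rational slopes, by sums-differences estimates, and that one cannot for irrational slopes.
\end{itemize}

The number $\frac12$ has a simple origin. The variables $(x,t)$ range over a plane, so only two of the expressions $x+t^i$ can serve as coordinates at once. To go further one has to use the nonlinear relation among three of them.

\subsection{The main result}

\begin{theorem}\label{main}
For each $n\ge3$ there is $c_*>0$ such that $H_\Gamma$ and $M_\Gamma$ are bounded from $L^{p_1}(\R)\times\dots\times L^{p_n}(\R)$ into $L^r(\R)$ whenever \eqref{holder} holds and
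\begin{equation}\label{range}
\frac1r<2+c_*\min_{1\le i\le n}\Big(1-\frac1{p_i}\Big).
\end{equation}
\end{theorem}

\begin{observation}
Proposition \ref{neg} below is a version of the counterexample in \cite{GLZ}. Together with Theorem \ref{main} it gives the following, for both operators.
\begin{enumerate}
\item Given $r>\frac1n$, the operator is bounded for \emph{all} exponents obeying \eqref{holder} if and only if $r\ge\frac12$. As far as we know, the endpoint $r=\frac12$ is new.
\item For $n=3$ boundedness forces $\frac1r\le2+2\min_i(1-\frac1{p_i})$. Thus \eqref{range} is sharp up to the constant.
\item For $n=3$ the question in \cite{GLZ} has a positive answer for all $r$ sufficiently close to $\frac12$, and a negative answer for $r<\frac5{12}$.
\end{enumerate}
We do not compute $c_*$. The infimum of the possible $r$ for $n=3$ lies in $[\frac5{12},\frac12)$, and we do not determine it.
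\end{observation}

\begin{observation}
Theorem \ref{main} is sensitive to the coefficients of the curve. The three components $\gamma_i$ of $(t,t^2/2,t^3/3)$ have the same derivative at $t=1$. If $f_i$ is the indicator of $\gamma_i(1)+[-C\rho^2,C\rho^2]$, then the corresponding operators are $\gtrsim\rho^2$ on $[-\rho,\rho]$. Letting $\rho\to0$ shows that $r\ge\frac12$ is necessary for that curve.
\end{observation}

\subsection{Main ideas; relevance}

We take our scheme from Gaitan and Lie \cite{GL}. The maximal function and the singular integral differ only in their low frequency parts. For the rest one may replace the supremum over scales by a sum of absolute values. That sum is estimated by playing two bounds against each other: one decays with the frequency, holds at a Banach point and is summed by orthogonality; the other has no decay but holds at the exponents one is aiming for.

We implement this by a Calder\'on--Zygmund decomposition, much as Christ and Zhou \cite{CZ} do for lacunary bilinear maximal functions. What is missing below $r=\frac12$ is the bound without decay. It is a statement about one positive single-scale operator, and it must be uniform in the scale. Its proof has three parts.

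\begin{itemize}
\item The decaying bound is used a second time, to discretize the problem.
\item If three sets nearly saturate the elementary estimate at $r=\frac12$, then they have the same density and are not concentrated in short intervals.
\item Such sets contradict Shmerkin's nonlinear version \cite{Sh} of Bourgain's projection theorem \cite{Bo}.
\end{itemize}

The last part is a statement of Elekes--Szab\'o type \cite{ES}. We count quadruples as Raz, Sharir and de Zeeuw do \cite{RSZ}, and the idea of applying \cite{Sh} to such quadruples is due to Raz and Zahl \cite{RZ}. The results of \cite{RZ} concern a fixed function, whereas our relation degenerates as the scale tends to $0$ or $\infty$. We therefore use coordinates, see \eqref{coords}, in which the relevant curvature survives in the limit.

\section{Notation}

We write $X\lesssim Y$ if $X\le CY$, where $C$ may depend on $n$ and on the Lebesgue exponents, but never on the scale. The set of scales is $\D:=\{\pm2^j:j\in\Z\}$. For $N\in\D$ put
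$$\gamma_i(t):=(Nt)^i,\qquad \phi_i(x,t):=x+\gamma_i(t),\qquad \ell_i:=|N|^i .$$
Given $S\subset\{1,\dots,n\}$, a tuple $f=(f_i)_{i\in S}$ and an interval $T\subset[1,2]$, set
$$A_N^T(f)(x):=\int_T\prod_{i\in S}f_i(\phi_i(x,t))\,dt,\qquad A_N:=A_N^{[1,2]},\qquad A_N^*(f):=\sup_{T\subset[1,2]}|A_N^T(f)| .$$
A dyadic decomposition in $t$ and an integration by parts give
\begin{equation}\label{dom}
|H_\Gamma(f)|\lesssim\sum_{N\in\D}A_N^*(f),\qquad M_\Gamma(f)\lesssim\sup_{N\in\D}A_N(|f_1|,\dots,|f_n|).
\end{equation}

For a power of two $\ell$, let $\E_\ell$ be the conditional expectation onto the dyadic intervals of length $\ell$. For an interval $I$, let $I^*$ be the concentric interval of length $(2^{n+1}+1)|I|$. We write $\mathfrak M$ for the Hardy--Littlewood maximal operator, $|Y|$ for Lebesgue measure, and $|Y|_\delta$ for the number of dyadic $\delta$-cubes meeting $Y$.

\section{Preliminaries: Smoothing; Reduction to the single-scale component}

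\subsection{Pairs of coordinates}

For $i\ne k$ let $\Delta_{ik}:=|\gamma_i'-\gamma_k'|/\max\{\ell_i,\ell_k\}$. Let $Z=Z_N$ be the set of $t\in[1,2]$ at which some $\Delta_{ik}$ vanishes.

\begin{lemma}\label{pairs}
We have $\#Z\le n^2$, and for $t\in[1,2]$ and distinct $i,k,l$,
$$\Delta_{ik}(t)\gtrsim\min\{1,\dist(t,Z)\},\qquad \Delta_{ik}(t)+\Delta_{il}(t)+\Delta_{kl}(t)\gtrsim1 .$$
If $\Delta_{ik}\ge\tau>0$ on an interval $T$, then
\begin{equation}\label{P}
\int_\R\int_T|f(\phi_i)\,g(\phi_k)|\,dt\,dx\le\frac{\|f\|_1\|g\|_1}{\tau\max\{\ell_i,\ell_k\}} .
\end{equation}
\end{lemma}

\begin{proof}
For all but finitely many $N$ we have $\Delta_{ik}\gtrsim1$ on $[1,2]$. For every $N$ the binomial $\gamma_i'-\gamma_k'$ has at most one positive zero, and that zero is simple. Three of the numbers $\gamma_d'(t)$ cannot coincide, because $\log|\gamma_d'(t)|=\log d+d\log|Nt|-\log t$ is strictly concave in $d$. Finally, \eqref{P} is the injective change of variables $(x,t)\mapsto(\phi_i,\phi_k)$.
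\end{proof}

\subsection{The high frequency estimate}

We use the real case of the multilinear Weyl inequality of Kosz, Mirek, Peluse, Wan and Wright. For monomials it can be rescaled to unit scale, where it reads as follows.

\begin{theorem}[\cite{KMPWW}]\label{weyl}
Let $k\ge2$ and let $d_1,\dots,d_k$ be distinct positive integers. There is $c>0$ such that if $R\ge1$ and, for some $i_0$, the Fourier transform of $F_{i_0}$ vanishes where $|\xi_{i_0}|\le R$, then
$$\Big\|\int_{1/2}^1\prod_{i=1}^kF_i(y+t^{d_i}e_i)\,dt\Big\|_{L^1_y(\R^k)}\lesssim R^{-c}\prod_{i=1}^k\|F_i\|_{L^k(\R^k)} .$$
\end{theorem}

\begin{lemma}\label{smooth}
There is $c_0\in(0,1)$ with the following property. Let $k=\#S\ge2$, let $m\ge0$ be an integer, and suppose that $\E_{2^{-m}\ell_{i_0}}f_{i_0}=0$ for some $i_0\in S$. Then for every interval $T\subset[1,2]$,
\begin{equation}\label{sm1}
\|A_N^T(f)\|_1\lesssim2^{-c_0m}\prod_{i\in S}\|f_i\|_k .
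\end{equation}
If moreover $|f_i|\le1$ for all $i$, and $I$ is a dyadic interval of length $\max_{i\in S}\ell_i$, then
\begin{equation}\label{sm2}
\int_IA_N^*(f)\lesssim2^{-c_0m/2}|I| .
\end{equation}
\end{lemma}

\begin{proof}
We may assume $c\le\frac1{2n}$ in Theorem \ref{weyl}. Let $v\in(\R\setminus\{0\})^S$. Apply that theorem to $F_i(y)=f_i(v\cdot y)\chi(y/L)$, where $\chi$ is a Schwartz function with $\chi(0)=1$ and compactly supported Fourier transform. Divide by $L^{k-1}$ and let $L\to\infty$. Uniformly in $v$ we obtain
\begin{equation}\label{oned}
\Big\|\int_{1/2}^1\prod_{i\in S}f_i(x+v_it^i)\,dt\Big\|_1\lesssim R^{-c}\prod_{i\in S}\|f_i\|_k\qquad\text{if $\hat f_{i_0}(\xi)=0$ for $|v_{i_0}\xi|\le2R$.}
\end{equation}
For $R<1$ this holds by H\"older's inequality.

Now split $f_{i_0}$ by a smooth Fourier cutoff at frequency $2^{m/2}/\ell_{i_0}$. By the mean zero hypothesis, the low frequency part has $L^k$ norm $\lesssim2^{-m/2}\|f_{i_0}\|_k$, so H\"older's inequality disposes of it. For the other part and $0<\tau\le2$, \eqref{oned} with $v_i=(N\tau)^i$ bounds the integral over $t\in[\tau/2,\tau]$ with constant $\lesssim\tau(\tau^n2^{m/2})^{-c}\lesssim\tau^{1/2}2^{-cm/2}$. Summing a geometric series, we bound the integral over any $[0,\tau]$. Taking a difference gives \eqref{sm1}.

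For \eqref{sm2}, restrict the $f_i$ to $I^*$ and cut $[1,2]$ into $K=\lceil2^{c_0m/2}\rceil$ equal intervals $T$. Then $A_N^*(f)\le 2/K+\sum_T|A_N^T(f)|$, and \eqref{sm1} applies.
\end{proof}

The next lemma sums \eqref{sm2} over all scales.

\begin{lemma}\label{sum}
Let $S\subset S'\subset\{1,\dots,n\}$ with $\#S\ge2$, let $2\le p<\infty$ and $W>0$, and let $s\ge0$ be an integer. For $N\in\D$ let $h_N=(h_{i,N})_{i\in S'}$ consist of functions bounded by $1$. Assume that
\begin{enumerate}
\item for $i\in S$ one has $\sum_N\|h_{i,N}\|_1\le W$;
\item for $i\in S'\setminus S$ the function $h_{i,N}=g_i$ does not depend on $N$, and $\|g_i\|_p^p\le W$;
\item for some $i_0\in S$ and all $N$ one has $\E_{2^{-s}\ell_{i_0}}h_{i_0,N}=0$.
\end{enumerate}
Then $\sum_N\|A_N^*(h_N)\|_1\lesssim2^{-c_1s}W$, where $c_1=c_1(n,p)>0$.
\end{lemma}

\begin{proof}
We induct on $\#S'$ and treat the ranges $|N|\ge1$ and $|N|<1$ separately. In each range there is a fixed $l\in S'$ with $\ell_l=\max_{i\in S'}\ell_i$. Pick $i\in S\setminus\{l\}$.

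Let $f$ be a tuple, indexed by $S'$, of functions bounded by $2$ that satisfies the mean zero hypothesis of Lemma \ref{smooth} with parameter $m$. Let $I$ be dyadic of length $\ell_l$, and let $\omega,\omega'$ be the averages of $|f_i|,|f_l|$ over $I^*$. The set $\{\Delta_{il}<\tau\}$ has measure $O(\tau)$, and its complement in $[1,2]$ consists of $O(1)$ intervals. So \eqref{P} gives $\int_IA_N^*(f)\lesssim|I|(\tau\omega+\tau^{-1}\omega\omega')$. Optimizing in $\tau$, we get the bound $|I|\,\omega\sqrt{\omega'}$. Its geometric mean with \eqref{sm2}, with weight $\vartheta=\frac1{2p+1}$ on the latter, is
$$2^{-c'm}|I|\,\omega^{1-\vartheta}(\omega')^{p\vartheta}\le2^{-c'm}|I|\big(\omega+(\omega')^p\big),\qquad c':=c_0\vartheta/2 .$$
Summing over $I$ yields
\begin{equation}\label{loc}
\|A_N^*(f)\|_1\lesssim2^{-c'm}\big(\|f_i\|_1+\|f_l\|_p^p\big).
\end{equation}

If $l\in S$, which is always so when $S'=S$, we sum \eqref{loc} over $N$ with $m=s$. If $l\notin S$, write
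$$g_l=\E_{\ell_l}g_l+\sum_{m\ge0}g_{N,m},\qquad g_{N,m}:=(\E_{2^{-m-1}\ell_l}-\E_{2^{-m}\ell_l})g_l .$$
For fixed $x$, the function $t\mapsto\E_{\ell_l}g_l(\phi_l(x,t))$ is bounded by $1$ and has $O(1)$ steps. Hence the first term contributes $\lesssim A_N^*((h_{k,N})_{k\in S'\setminus\{l\}})$, and the inductive hypothesis applies. For the other terms we use \eqref{loc} with parameter $\max\{s,m\}$. For fixed $m$ we have $\sum_N\|g_{N,m}\|_p^p\lesssim\|g_l\|_p^p$, by orthogonality if $p=2$ and by interpolation with $p=\infty$ in general. These terms therefore contribute $\lesssim\sum_m2^{-c'\max\{s,m\}}W\lesssim2^{-c's/2}W$.
\end{proof}

\subsection{Reduction to the single-scale component}

Call $(p_i)_{i\in S}$ \emph{admissible} if $1<p_i<\infty$ and
$$\sum_{i\in S}\frac1{p_i}<2+c_*\min_{i\in S}\Big(1-\frac1{p_i}\Big).$$
This condition is open, and it passes to subsets of $S$. Section \ref{single} is devoted to the following result.

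\begin{theorem}\label{ss}
There is $c_*=c_*(n)>0$ such that if $\#S\ge2$, $(p_i)_{i\in S}$ is admissible and $\frac1r=\sum_{i\in S}\frac1{p_i}$, then
$$\sup_{N\in\D}\|A_N(f)\|_r\lesssim\prod_{i\in S}\|f_i\|_{p_i}.$$
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main} from Theorem \ref{ss}]
We use the fact that both operators are bounded when \eqref{holder} holds with $r>1$. For $H_\Gamma$ this is proved in \cite{HL1} for $n=3$ and in \cite{GLZ} in general. For $M_\Gamma$ it follows from H\"older's inequality, since the maximal averages of $|f(x+t^i)|$ are $\lesssim\mathfrak Mf(x)$.

By the multilinear Marcinkiewicz theorem \cite{GK} it suffices to prove weak type bounds at all admissible exponents. We may take the $f_i$ to be finite linear combinations of indicators of dyadic intervals, nonnegative in the case of $M_\Gamma$. For step functions the principal value exists off a finite set, and bounds for smooth inputs carry over by mollification and Fatou's lemma. Let $\mathcal T$ denote $|H_\Gamma|$ or $\sup_N|A_N|$. By homogeneity we must show that
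$$|\{\mathcal T(f)>C\}|\lesssim W\qquad\text{if }\|f_i\|_{p_i}^{p_i}=W\text{ for all }i .$$

The dyadic Calder\'on--Zygmund decomposition for $|f_i|^{p_i}$ at height $1$ gives $f_i=g_i+b_i$ with $b_i=\sum_Ib_{i,I}$. Here the intervals $I$ are disjoint and have total length at most $W$, and $b_{i,I}$ is supported on $I$ and has mean zero. Moreover $\|b_i\|_{p_i}^{p_i}\lesssim W$, $|g_i|\lesssim1$, and $\|g_i\|_u^u\lesssim W$ for $u\ge p_i$. Expand, and consider the term in which $b_i$ appears exactly for $i\in S$.

\smallskip
\noindent\textbf{Case 1.} $\#S\le1$. Measure the functions $g_i$ in $L^u$ with $u$ large, so that the target exponent exceeds $1$. Chebyshev's inequality finishes this case.

\smallskip
\noindent\textbf{Case 2.} $\#S\ge2$. Discard the union of all the intervals $I^*$, which has measure $O(W)$. Outside it, $b_{i,I}$ contributes at the scale $N$ only if $|I|\le\ell_i$. Let $b_{i,N,s}$ be the sum of the $b_{i,I}$ with $|I|=2^{-s}\ell_i$. By \eqref{dom}, for either choice of $\mathcal T$, our term is $\lesssim\sum_{\mathbf s}U_{\mathbf s}$, where $\mathbf s=(s_i)_{i\in S}$ runs over tuples of nonnegative integers and
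$$U_{\mathbf s}:=\sum_{N}A_N^*\big((b_{i,N,s_i})_{i\in S},(g_i)_{i\notin S}\big).$$

Fix $\mathbf s$. Put $s=\max_is_i$ and $L=2^{c_1s/(2n)}$, with $c_1$ from Lemma \ref{sum} for $p=\max\{2,p_1,\dots,p_n\}$. On each $I$, let $b_i''$ be $b_i\one_{\{|b_i|>L\}}$ minus its mean over $I$, and let $b_i'=b_i-b_i''$. Both have mean zero on every $I$, and $|b_i'|\le2L$. For $1\le q_i<p_i$,
$$\|b_i'\|_{q_i}^{q_i}\lesssim W,\qquad\|b_i''\|_{q_i}^{q_i}\lesssim L^{q_i-p_i}W .$$
Accordingly $U_{\mathbf s}\le U'+U''$, where $U'$ involves only the $b_i'$ and $U''$ collects the terms with at least one $b_i''$. Lemma \ref{sum} gives
$$\|U'\|_1\lesssim L^n2^{-c_1s}W=2^{-c_1s/2}W .$$

Since $\#S\ge2$, there is an admissible $(q_i)_{i\in S}$ with $q_i<p_i$ and $\frac1q:=\sum_{i\in S}\frac1{q_i}\ge1$. Indeed, if $\sum_S\frac1{p_i}\ge1$ we decrease the $p_i$ slightly, and otherwise we decrease them until the sum equals $1$. Consider one term of $U''$, with inputs $\tilde b_i\in\{b_i',b_i''\}$. Bound the $g_i$ in $L^\infty$ and apply Theorem \ref{ss} to the absolute values of the other inputs. Since $q\le1$, the $q$-th power of the $L^q$ quasinorm of this term is
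$$\lesssim\sum_N\prod_{i\in S}\|\tilde b_{i,N,s_i}\|_{q_i}^q\lesssim\prod_{i\in S}\|\tilde b_i\|_{q_i}^q\lesssim L^{-c}W$$
for some $c>0$. In the middle step we used H\"older's inequality in $N$ and the disjointness of the supports for different $|N|$.

Chebyshev's inequality now gives $|\{U_{\mathbf s}>2^{-c_2s}\}|\lesssim2^{-c_2s}W$ for some $c_2>0$. Summing in $\mathbf s$ completes the proof.
\end{proof}

\section{Boundedness properties of $A_N$}\label{single}

Throughout this section $F_i\subset\R$ are sets of finite measure, $A^T:=A_N^T((\one_{F_i})_{i\in S})$ and $A:=A^{[1,2]}$. We consider $0<\lambda\le1$ and a set $E$ such that
\begin{equation}\label{setup}
0<|E|<\infty,\qquad A\ge\lambda\ \text{ on }E,\qquad\text{and we put}\quad\alpha_i:=|F_i|/|E| .
\end{equation}
The restricted weak type estimate at $\frac1{p_i}=\theta_i$ is the inequality $\lambda\lesssim\prod_i\alpha_i^{\theta_i}$.

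Except in the proof of Theorem \ref{ss}, the set $S=\{d_1,d_2,d_3\}$ has three elements, ordered so that $\ell_{d_1}\le\ell_{d_2}\le\ell_{d_3}$, and we index all objects by $1,2,3$. After a dilation of the $x$-axis by $N^{d_3}$, which preserves dyadic intervals up to endpoints, we may assume that
$$\gamma_1(t)=\e\e't^{d_1},\quad\gamma_2(t)=\e t^{d_2},\quad\gamma_3(t)=t^{d_3},\qquad\ell_1=|\e\e'|,\quad\ell_2=|\e|,\quad\ell_3=1,$$
with $0<|\e|,|\e'|\le1$. We write $\Pi:=\alpha_1\alpha_2\alpha_3$.

\subsection{Bounds on the face $r=\frac12$}

\begin{lemma}\label{face}
For $i\ne k$ one has $\lambda\lesssim\log^2(2/\lambda)\,\alpha_i\alpha_k$. For every interval $T\subset[1,2]$,
\begin{equation}\label{short}
\int_\R(A^T)^{1/2}\lesssim|T|^{1/6}\,\Pi^{1/3}|E| .
\end{equation}
In particular $\lambda\lesssim\Pi^{2/3}$.
\end{lemma}

\begin{proof}
We use the localization argument of Kenig and Stein \cite{KS}. Suppose $i<k$ and $\Delta_{ik}\ge\tau$ on an interval $T'$. Partition $\R$ into intervals $I$ of length $\ell_k|T'|$. The sets $\phi_i(I\times T')$ have bounded overlap, and so do the sets $\phi_k(I\times T')$. Apply the Cauchy--Schwarz inequality on each $I$, then \eqref{P}, then the Cauchy--Schwarz inequality in $I$. This gives
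\begin{equation}\label{ks}
\int_\R(A^{T'})^{1/2}\lesssim\big(\tau^{-1}|T'|\,|F_i|\,|F_k|\big)^{1/2}.
\end{equation}

Decompose $T\setminus Z$ into intervals $T'$ of length at most $\dist(T',Z)$ and at most a small constant, with $O(1)$ intervals in each dyadic range of lengths. By Lemma \ref{pairs}, on $T'$ we may take $\tau\gtrsim|T'|$ for all three pairs and $\tau\gtrsim1$ for at least one pair. The geometric mean of the three bounds \eqref{ks} is then $\lesssim|T'|^{1/6}\Pi^{1/3}|E|$, and summation gives \eqref{short}.

For the first claim take $T=[1,2]$. The intervals $T'$ shorter than a small multiple of $\lambda$ contribute at most $\lambda/2$ to $A$. Apply \eqref{ks} to the remaining $O(\log(2/\lambda))$ intervals.
\end{proof}

The first claim does not use the third set, so it also holds when $\#S=2$.

\subsection{Bounds beyond the face $r=\frac12$}

The main step is to show that $\lambda\lesssim\Pi^{2/3}$ is far from sharp when $\lambda$ is small.

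\begin{proposition}\label{gain}
For each $\kappa\in(0,1)$ there are $\eta,\delta_0>0$, depending only on $\kappa$ and $n$, such that the following holds for dyadic $\delta<\delta_0$. If each $F_i$ is a union of dyadic intervals of length $\delta\ell_i$, and \eqref{setup} holds with $\delta\le\lambda\le\delta^\kappa$, then $\lambda\le\delta^\eta\,\Pi^{2/3}$.
\end{proposition}

We postpone the proof to Subsection \ref{core} and first draw the consequences.

\begin{proposition}\label{rwt}
There is $\theta_*=\theta_*(n)\in(\frac23,1)$ such that \eqref{setup} implies $\lambda\lesssim\Pi^{\theta_*}$.
\end{proposition}

\begin{proof}
It suffices to show that $\lambda/\Pi^{2/3}\lesssim\lambda^c$ for some small $c>0$. We may assume that $\Pi\le1$ and, by Lemma \ref{face}, that $\lambda$ is small. Choose a dyadic $\delta$ comparable to $\lambda^{2/c_0}$ and put $g_i=\E_{\delta\ell_i}\one_{F_i}$. By \eqref{sm1},
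$$\|A-A_N(g)\|_1\lesssim\lambda^2\,\Pi^{1/3}|E| ,$$
so $A_N(g)\ge\lambda/2$ on at least half of $E$.

The values $g_i\le\lambda/12$ contribute at most $\lambda/4$ to $A_N(g)$. Sort the other values into level sets $\{\beta_i/2<g_i\le\beta_i\}$ with dyadic $\beta_i\le1$. There are $L\lesssim\log^3(2/\lambda)$ triples $(\beta_1,\beta_2,\beta_3)$. For one of them the level sets satisfy \eqref{setup} with
$$\lambda'=\frac{\lambda}{4L\beta},\qquad|E'|\ge\frac{|E|}{2L},\qquad\Pi'\lesssim\frac{L^3\Pi}{\beta},\qquad\text{where }\beta:=\beta_1\beta_2\beta_3 .$$
Hence $\lambda/\Pi^{2/3}\lesssim L^3\beta^{1/3}\lambda'/(\Pi')^{2/3}$. If $\beta\le\lambda^{1/2}$, this is $\lesssim L^3\lambda^{1/6}$ by Lemma \ref{face}. Otherwise $\delta\le\lambda'\le\lambda^{1/2}\le\delta^{c_0/5}$, and Proposition \ref{gain} gives the bound $L^3\delta^\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ss}]
Let $\#S\ge2$ and assume \eqref{setup}. Omitting some of the sets only increases $A$. So for every $\varsigma>0$ and distinct $i,k,l\in S$,
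$$\lambda\le1,\qquad\lambda\le\alpha_i,\qquad\lambda^{1+\varsigma}\lesssim_\varsigma\alpha_i\alpha_k,\qquad\lambda\lesssim(\alpha_i\alpha_k\alpha_l)^{\theta_*}.$$
The polytope $\{\theta\in[0,1]^S:\sum\theta_i\le2\}$ has vertices $0$, $e_i$ and $e_i+e_k$. Taking geometric means, we get $\lambda\lesssim\prod\alpha_i^{\theta_i}$ whenever $\theta\in[0,1)^S$ and $\sum\theta_i<2$.

Set $c_*=(3\theta_*-2)/n$. Suppose $\theta\in(0,1)^S$ and $2\le\sum\theta_i<2+c_*\tau$, where $\tau=1-\max\theta_i$. Then $\#S\ge3$, and the three largest coordinates $\theta_i,\theta_k,\theta_l$ are at least $2\tau/n$. With $w=\tau/n$ we can therefore write
$$\theta=w\,\theta_*(e_i+e_k+e_l)+(1-w)\theta',\qquad\theta'\in[0,1)^S,\quad\textstyle\sum_j\theta_j'<2 .$$
Thus the restricted weak type estimate holds, uniformly in $N$, on the whole open set of admissible exponents. The strong type estimate follows from \cite{GK}.
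\end{proof}

\subsection{The proof of Proposition \ref{gain}}\label{core}

We need the planar case of Shmerkin's nonlinear projection theorem; see also \cite{RZ}. We state it with non-concentration at all radii, which is more than \cite{Sh} requires.

\begin{theorem}[{\cite[Theorem 1.7]{Sh}}]\label{proj}
For each $\kappa'\in(0,\frac12]$ there are $\sigma,\delta_1>0$ such that the following holds for dyadic $\delta<\delta_1$. Let $X\subset[0,1]^2$ be a nonempty union of dyadic $\delta$-squares with
$$|X|\le\delta^{\kappa'},\qquad|X\cap B(\zeta,\rho)|\le\delta^{-\sigma}\rho^{\kappa'}|X|\quad\text{for all $\zeta\in\R^2$ and $\rho\ge\delta$}.$$
Let $(\pi_z)_{z\in\mathcal Z}$ be a Borel family of real functions on $(-1,2)^2$ with $\|\pi_z\|_{C^2}\le10$ and $|\nabla\pi_z|\ge\frac1{10}$. Let $\nu$ be a probability measure on $\mathcal Z$ such that
$$\nu\{z:\angle(\nabla\pi_z(\zeta),\mathfrak l)\le\rho\}\le\delta^{-\sigma}\rho^{\kappa'}$$
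for all $\zeta\in X$, all lines $\mathfrak l$ and all $\rho\ge\delta$. Then there is $z\in\mathcal Z$ such that $|\pi_z(X')|_\delta\ge\delta^{-\sigma}|X|_\delta^{1/2}$ for every measurable $X'\subset X$ with $|X'|\ge\delta^\sigma|X|$.
\end{theorem}

Suppose, for a contradiction, that $\lambda>\delta^\eta\Pi^{2/3}$. Write $X\lessapprox Y$ if $X\le\delta^{-C\eta}Y$ with $C$ depending only on $n$, and $X\approx Y$ if $X\lessapprox Y\lessapprox X$. We take $\eta$ small in terms of $\kappa$ and $n$. Then we take $\delta$ so small that constants and powers of $\log(1/\delta)$ are $\lessapprox1$. Put
$$\alpha:=\lambda^{1/2}\le\delta^{\kappa/2}.$$

\smallskip
\noindent\textbf{Step 1. Localization.}
Lemma \ref{face} gives $\alpha_i\alpha_k\gtrapprox\alpha^2$ for each pair, while $\Pi\lessapprox\alpha^3$. Hence $\alpha_i\lessapprox\alpha$ for $i=1,2,3$.

Cut $[1,2]$ into dyadic intervals $T$ of length $\rho_0$, comparable to $\delta^{4\eta}$. By \eqref{short}, each satisfies $\int(A^T)^{1/2}\lesssim\delta^{\eta/6}\lambda^{1/2}|E|$. So, on at least half of $E$, the $O(1)$ intervals within distance $\rho_0$ of $Z$ contribute less than $\lambda/2$ to $A$. By the pigeonhole principle there are an interval $T$ and a set $E_1\subset E$ with
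$$\Delta_{ik}\gtrsim\rho_0\ \text{ on $T$ for all pairs},\qquad|E_1|\gtrapprox|E|,\qquad A^T\ge\rho_0\lambda/2\ \text{ on }E_1 .$$
By the weak type $(1,1)$ inequality we may discard at most half of $E_1$ and assume that
\begin{equation}\label{HL}
\mathfrak M\one_{F_2}\lessapprox\alpha\quad\text{on }E_1 .
\end{equation}

Since $\sum_i|F_i|\lessapprox\alpha|E_1|$, there is a dyadic unit interval $I_0$ with $\sum_i|F_i\cap I_0^*|\lessapprox\alpha|E_1\cap I_0|$ and $|E_1\cap I_0|>0$. Replace $E_1$ by $E_1\cap I_0$ and $F_i$ by $F_i\cap I_0^*$. Now \eqref{P} for the pair $(2,3)$ gives $\alpha^2|E_1|\lessapprox\alpha^2|E_1|^2$. Therefore
$$|E_1|\approx1,\qquad|F_i|\lessapprox\alpha .$$
Choose a measurable set
$$G\subset\{(x,t)\in E_1\times T:\ \phi_i(x,t)\in F_i\text{ for }i=1,2,3\}$$
whose section over each $x\in E_1$ has measure exactly $\rho_0\lambda/2$. Then $|G|\approx\alpha^2$.

\smallskip
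\noindent\textbf{Step 2. Non-concentration.}
We claim that there are $F_2'\subset F_2$ and $F_3'\subset F_3$ such that
\begin{equation}\label{frost}
|F_i'\cap I|\lessapprox\alpha|I|^{1/2}\qquad\text{for $i=2,3$ and all intervals $I$ with }|I|\ge\delta,
\end{equation}
and such that $G':=G\cap\{\phi_2\in F_2',\ \phi_3\in F_3'\}$ has measure at least $|G|/2$.

Fix a dyadic $\rho\in[\delta,\rho_0]$. Put $r_1=r_2=\ell_2\rho$ and $r_3=\rho$, and tile $\R\times T$ by dyadic boxes $B$ of size $\ell_2\rho\times\rho$. On each box, $\phi_i$ varies by $O(r_i)$. For a large constant $C_0$ let
$$m_i(x,t):=r_i^{-1}\big|\{y\in F_i:|y-\phi_i(x,t)|\le C_0r_i\}\big| .$$
By \eqref{P} and by the size of the sections of $G$, at every point of $B$ we have
\begin{equation}\label{local}
\frac{|G\cap B|}{|B|}\lessapprox\min\Big\{m_1m_2,\ m_1m_3,\ m_2m_3,\ \frac{\alpha^2}\rho\Big\}.
\end{equation}
Let $\tilde E$ be the union of the dyadic intervals $J$ of length $\ell_2$ that meet $E_1$. Then
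\begin{equation}\label{global}
\iint_{\tilde E\times T}m_im_k\lessapprox\alpha^2\qquad(i<k).
\end{equation}
For $k=3$ this is immediate from \eqref{P}. For the pair $(1,2)$, \eqref{P} and \eqref{HL} bound the integral over $J\times T$ by
$$\lessapprox\ell_2^{-1}|F_1\cap CJ|\,|F_2\cap CJ|\lessapprox\alpha|F_1\cap CJ|,$$
where $CJ$ is a fixed dilate of $J$. Summing over $J$ gives \eqref{global}.

Let $K\ge1$. Call $y\in F_i$ \emph{$\rho$-heavy} if $|F_i\cap[y-r_i,y+r_i]|\ge K\alpha\rho^{-1/2}r_i$. Suppose $\phi_i(B)$ contains such a point. Then $m_i\ge K\alpha\rho^{-1/2}$ throughout $B$. Let $k,l$ be the other two indices. Where $m_k\le\alpha\rho^{-1/2}$ we have $m_km_l\le K^{-1}m_im_l$. Elsewhere we have $\alpha^2/\rho\le K^{-1}m_im_k$. In both cases \eqref{local} applies, and so
$$|G\cap B|\lessapprox K^{-1}\iint_B(m_im_k+m_im_l).$$
By \eqref{global}, the part of $G$ on which $\phi_i$ is $\rho$-heavy has measure $\lessapprox K^{-1}\alpha^2$.

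Take $K=\delta^{-C\eta}$ with $C$ large, and let $F_i'$ consist of the points of $F_i$ that are $\rho$-heavy for no dyadic $\rho\in[\delta,\rho_0]$. Then $|G'|\ge|G|/2$. The density of $F_i'$ is $\lessapprox\alpha\rho^{-1/2}$ in every interval of length $r_i$, and hence in every interval of length $\rho$. This proves \eqref{frost} for $|I|\le\rho_0$. For longer intervals it follows from $|F_i|\lessapprox\alpha$.

\smallskip
\noindent\textbf{Step 3. Quadruples and curvature.}
Put
$$P(t):=t^{d_2}-\e't^{d_1},\qquad Q(t):=t^{d_3}-\e\e't^{d_1},\qquad R:=Q-\e P=t^{d_3}-\e t^{d_2}.$$
Then $\phi_2=\phi_1+\e P$ and $\phi_3=\phi_1+Q$. Also $|P'|,|Q'|,|R'|$ equal $\Delta_{12},\Delta_{13},\Delta_{23}$, so they are $\gtrsim\rho_0$ on $T$. They remain so within a small multiple of $\rho_0$ from $T$.

For $a\in F_1$ let $T_a:=\{t:(a-\gamma_1(t),t)\in G'\}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{cs}
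\big|\{(a,t,t'):a\in F_1,\ t,t'\in T_a\}\big|\ge|G'|^2/|F_1|\gtrapprox\alpha^3 .
\end{equation}
Since $a+Q(T_a)\subset F_3'$, \eqref{frost} gives
\begin{equation}\label{fibre}
|T_a\cap I|\lessapprox\alpha|I|^{1/2}\qquad\text{for }|I|\ge\delta .
\end{equation}

On $\R\times T\times T$ we introduce the coordinates
\begin{equation}\label{coords}
y:=a+\e P(t),\qquad z:=a+Q(t),\qquad u:=P(t')-P(t).
\end{equation}
The Jacobian is $|R'(t)P'(t')|\approx1$. The inverse map is determined by $R(t)=z-y$ and $P(t')=P(t)+u$. Define
$$V(y,z,u):=Q(t')-Q(t).$$
This function is smooth on a neighbourhood of radius $\gtrapprox1$ of the image of $\R\times T\times T$, and its derivatives of order at most three are $\lessapprox1$ there. The chain rule gives
$$V_u=\frac{Q'(t')}{P'(t')},\qquad\frac{V_y}{V_u}=\frac{Q'(t)P'(t')-P'(t)Q'(t')}{R'(t)\,Q'(t')},\qquad\partial_z\Big(\frac{V_y}{V_u}\Big)=\frac{\mathcal K(t,t')}{R'(t)^3P'(t')Q'(t')^2},$$
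where $\mathcal K$ is a polynomial in $t,t',\e,\e'$.

We claim that for every $(\e,\e')\in[-1,1]^2$, zero values included, $\mathcal K$ is not identically zero in $(t,t')$. Work near a point $t=t'$ where $P'Q'R'\ne0$, and let $\psi=Q'/P'$. Then $V=\psi(t)u+O(u^2)$, and so
$$\frac{V_y}{V_u}=-\frac{\psi'(t)}{\psi(t)R'(t)}\,u+O(u^2).$$
If $\mathcal K\equiv0$, then the rational function $\psi'/\psi$ is a constant multiple of the nonzero polynomial $R'$. Since $\psi'/\psi$ tends to $0$ at infinity, the constant is zero, and $\psi$ is constant. This is impossible, because $t^{d_3}$ occurs in $Q$ and not in $P$. The claim follows. By compactness, some coefficient of $\mathcal K$, as a polynomial in $(t,t')$, has modulus $\gtrsim1$, uniformly in $\e$ and $\e'$.

Let $D=O(1)$ bound the degree of $\mathcal K$. If a real polynomial of degree at most $D$ has a coefficient of modulus at least $\beta$, then the subset of $[1,2]$ where its modulus is less than $\tau$ is covered by $O(1)$ intervals of length $O((\tau/\beta)^{1/D})$. Apply this first to a suitable coefficient of a power of $t'$, viewed as a polynomial in $t$, and then in the variable $t'$. We find that for $t$ outside $O(1)$ intervals of length $O(\tau^{1/(2D)})$, the set $\{t':|\mathcal K(t,t')|<\tau\}$ is covered by $O(1)$ intervals of that length.

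By \eqref{fibre}, the triples in \eqref{cs} with $|\mathcal K|<\tau$ have measure $\lessapprox\tau^{1/(4D)}\alpha^3$. We choose $\tau=\delta^{C\eta}$ with $C$ large, and discard them. The remaining triples still have measure $\gtrapprox\alpha^3$.

Now cut the $(y,z,u)$-space into dyadic cubes of side $\rho_1$, comparable to $\delta^{C'\eta}$ with $C'$ still larger. One cube $I\times J\times U$ contains a set $\mathcal Q$ of remaining triples with $|\mathcal Q|\gtrapprox\alpha^3$. If $C'$ is large enough, then $V$ is defined on the threefold dilate of this cube, and there
\begin{equation}\label{nondeg}
|V_u|\gtrapprox1,\qquad|\partial_z(V_y/V_u)|\gtrapprox1,\qquad\rho_1\sup|\nabla^2V|\le\tfrac1{100}\inf|V_u| .
\end{equation}
Every $(y,z,u)\in\mathcal Q$ satisfies
\begin{equation}\label{quad}
y\in F_2',\qquad z\in F_3',\qquad y+\e u\in F_2,\qquad z+V(y,z,u)\in F_3 .
\end{equation}

\smallskip
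\noindent\textbf{Step 4. A planar set with many small projections.}
Let $\mathcal Q_y$ be the section of $\mathcal Q$ over $y$. Let $U_y$ be the union of the dyadic $\delta$-intervals in $U$ that contain a point $u$ with $y+\e u\in F_2$. If $\mathcal Q_y\ne\emptyset$, then $y$ is within $O(\ell_2)$ of $E_1$. Since $F_2$ is a union of intervals of length $\delta\ell_2$, \eqref{HL} then gives $|U_y|\lessapprox\alpha$. In particular $|\mathcal Q_y|\le|F_3||U_y|\lessapprox\alpha^2$.

Hence the set
$$Y:=\{y:|\mathcal Q_y|\ge|\mathcal Q|/(2|F_2|)\}\subset F_2'$$
has measure $\gtrapprox\alpha$. For $y\in Y$ we have $|\mathcal Q_y|\approx\alpha^2$ and $|U_y|\approx\alpha$.

By dyadic pigeonholing there are $\mu\le\delta$ and distinct dyadic $\delta$-intervals $I_1,\dots,I_M\subset I$ such that $\mu\le|Y\cap I_j|\le2\mu$ and $M\mu\gtrapprox\alpha$. Thus $M\gtrapprox\alpha/\delta$. By \eqref{frost}, an interval of length $\rho\ge\delta$ meets $\lessapprox\rho^{1/2}M$ of the $I_j$. Pick $y_j\in Y\cap I_j$ and set
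$$X:=\bigcup_jI_j\times U_{y_j},\qquad X_z:=\bigcup_jI_j\times\{u:(y_j,z,u)\in\mathcal Q\}\subset X .$$
Then $|X|\approx\alpha\delta M$, and consequently
\begin{equation}\label{Xprop}
|X|\lessapprox\alpha\le\delta^{\kappa/2},\qquad|X|_\delta^{1/2}\gtrapprox\alpha/\delta,\qquad|X\cap B(\zeta,\rho)|\lessapprox\rho^{1/2}|X|\quad(\rho\ge\delta).
\end{equation}
Moreover $\int_{F_3'}|X_z|\,dz=\delta\sum_j|\mathcal Q_{y_j}|\gtrapprox\alpha|X|$. So there is $\mathcal Z\subset F_3'\cap J$ with $|\mathcal Z|\gtrapprox\alpha$ such that $|X_z|\gtrapprox|X|$ for all $z\in\mathcal Z$. Let $\nu$ be normalized Lebesgue measure on $\mathcal Z$. By \eqref{frost}, it gives mass $\lessapprox\rho^{1/2}$ to intervals of length $\rho\ge\delta$.

Write $V^z(y,u):=V(y,z,u)$. By \eqref{quad} and $|V_y|\lessapprox1$, every point of $V^z(X_z)$ is at distance $\lessapprox\delta$ from $F_3-z$. As $F_3$ is a union of $\delta$-intervals,
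\begin{equation}\label{small}
|V^z(X_z)|_\delta\lessapprox\alpha/\delta\lessapprox|X|_\delta^{1/2}\qquad\text{for every }z\in\mathcal Z .
\end{equation}

Finally we rescale $I\times U$ to the unit square. If $\zeta_0$ is its lower left corner, put
$$\pi_z(\zeta):=\frac{V^z(\zeta_0+\rho_1\zeta)-V^z(\zeta_0)}{\rho_1|\nabla V^z(\zeta_0)|}.$$
By the last inequality in \eqref{nondeg}, $\|\pi_z\|_{C^2}\le10$ and $|\nabla\pi_z|\ge\frac1{10}$ on $(-1,2)^2$. For fixed $\zeta$, the direction of $\nabla\pi_z(\zeta)$ is given by the angle $\arctan(V_y/V_u)$. By \eqref{nondeg} this angle is monotone in $z\in J$, with derivative of modulus $\gtrapprox1$. Hence
$$\nu\{z:\angle(\nabla\pi_z(\zeta),\mathfrak l)\le\rho\}\lessapprox\rho^{1/2}\qquad(\rho\ge\delta).$$

The rescaling changes \eqref{Xprop} and \eqref{small} only by factors $\approx1$. Let $\sigma$ be given by Theorem \ref{proj} for $\kappa'=\kappa/4$. If $\eta$ is small enough in terms of $\sigma$, $\kappa$ and $n$, that theorem applies at the scale $\delta/\rho_1$. Its conclusion, for the rescaled set $X_z$, contradicts \eqref{small}. This proves Proposition \ref{gain}, and with it Theorem \ref{main}. \qed

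\section{Unboundedness beyond the faces $\frac3{p_i}+\frac1{p_k}+\frac1{p_l}=4$}

The obstruction in this section comes from Guo, Li and Zhan \cite[Appendix B]{GLZ}. We include a proof of the form used in the introduction.

\begin{proposition}\label{neg}
If $H_\Gamma$ or $M_\Gamma$ is bounded at exponents obeying \eqref{holder}, then $\frac3{p_i}+\frac1{p_k}+\frac1{p_l}\le4$ for all distinct $i,k,l$.
\end{proposition}

\begin{proof}
Write $\gamma_1,\gamma_2,\gamma_3$ for $t^i,t^k,t^l$. For $j=2,3$ put $w_j=\gamma_j'/(\gamma_1'-\gamma_j')$, and let $\omega=w_2/(w_3-w_2)$. The rational function $\omega$ is not constant, because $w_2/w_3=(\gamma_1'/\gamma_3'-1)/(\gamma_1'/\gamma_2'-1)$ is not. Fix $t_0>0$ at which the $\gamma_j'$ are distinct and $\omega'\ne0$.

For $x$ in a small interval $J$ about $x_0=-\gamma_1(t_0)$, let $t(x)$ be the solution near $t_0$ of $x+\gamma_1(t)=0$. We regard $w_j$ and $\omega$ as functions of $x$ through $t(x)$. For $j=2,3$ the map $\beta_j(x)=x+\gamma_j(t(x))$ is a diffeomorphism on $J$. Choose $\Theta$ with $\Theta'=1/(w_3-w_2)$, and put $\Theta_j=\Theta\circ\beta_j^{-1}$. With $a=x+\gamma_1(t)$, Taylor's formula gives
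$$\Theta_2(x+\gamma_2(t))=\Theta(x)+a\,\omega(x)+O(a^2),\qquad\Theta_3(x+\gamma_3(t))=\Theta(x)+a\,\omega(x)+a+O(a^2).$$
For a large integer $L$, let $f_i,f_k,f_l$ be the indicators of
$$F_1=\bigcup_{m=0}^L\big[mL^{-3},mL^{-3}+L^{-4}\big],\qquad F_j=\Theta_j^{-1}\big(L^{-3}\Z+[-CL^{-4},CL^{-4}]\big)\quad(j=2,3).$$
Then $|F_1|\lesssim L^{-3}$ and $|F_2|,|F_3|\lesssim L^{-1}$. Let each remaining $f_d$ be the indicator of a fixed small neighbourhood of $x_0+t_0^d$. For $x\in J$ only values of $t$ near $t_0$ contribute, so the kernel of $H_\Gamma$ is positive there.

Let $c>0$ be small. For at least half of the points $x$ in the middle half of $J$ we have $\dist(q\omega(x),\Z)>1/L$ for all integers $1\le q\le cL$. For such $x$, Dirichlet's theorem gives a reduced fraction with denominator $q\in(cL,L]$ within $1/(qL)$ of $\omega(x)$. Hence the multiples $m\omega(x)$, $0\le m\le L$, are $O(1/L)$-dense modulo $1$.

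Choose $m$ with $\dist(L^3\Theta(x)+m\omega(x),\Z)\lesssim1/L$. If $C$ is large, then every $t$ near $t_0$ with $a\in[mL^{-3},mL^{-3}+L^{-4}]$ satisfies $x+\gamma_j(t)\in F_j$ for $j=1,2,3$. So both operators are $\gtrsim L^{-4}$ on a set of measure $\gtrsim1$. Boundedness gives $L^{-4}\lesssim L^{-3/p_i-1/p_k-1/p_l}$, and we let $L\to\infty$.
\end{proof}

\end{document}
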